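\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bfv}{\boldsymbol{v}}
\newcommand{\bfx}{\boldsymbol{x}}
\newcommand{\bfz}{\boldsymbol{z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Varshamov--Tenengolts Codes Are Optimal\\ up to an Exponentially Small Fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Motivated by the role of Varshamov--Tenengolts (VT) codes in coding for the Levenshtein and Damerau distances, we study the conjecture that they are the largest binary single deletion-correcting codes. Known upper bounds exceed their size by $2^{n-O(\log n)}$ codewords. We first show that every single deletion-correcting code of length $n$ has at most $2^n/(n+1)+10\,(5/2)^{n/2}$ codewords. The conjecture therefore holds up to an additive error $O(2^{0.661n})$, and every optimal code is perfect outside an exponentially small fraction of the received words. The proof obtains sphere-packing weights from a differential equation in two noncommuting variables, which is solved in closed form. We then treat a block of deletions over any fixed alphabet, and show in particular that Levenshtein's code for two adjacent deletions is also optimal up to an exponentially small fraction.
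\end{abstract}

\section{Introduction}\label{sec:intro}

Deletions are the basic synchronization error in storage and communication, and the basic tool for correcting them is the checksum of Varshamov and Tenengolts~\cite{VT}. Levenshtein~\cite{Lev66} showed that it splits the binary words of length $n$ into $n+1$ single deletion-correcting codes. Many later constructions are built from these codes. One example is the work of Gabrys, Yaakobi and Milenkovic~\cite{GYM} on DNA-based storage, which introduced codes in the Damerau distance for deletions, adjacent transpositions, and their block versions. There the VT checksum is the main component, and the largest single deletion-correcting code is the benchmark for redundancy.

The size $N(n)$ of that largest code is not known. A long-standing conjecture, stated in Sloane's survey~\cite{Sloane}, asserts that it equals the size of the VT code with checksum zero. This size is $2^n/(n+1)+O(2^{n/3})$. The conjecture has been verified by computer for $n\leq 11$~\cite{NHAN}. For general $n$, Levenshtein~\cite{Lev66} proved that $N(n)$ is asymptotic to $2^n/n$. Kulkarni and Kiyavash~\cite{KK} viewed a code as a matching in a hypergraph and used linear programming duality to obtain $N(n)\leq(2^n-2)/(n-1)$. Better dual solutions were found by Fazeli, Vardy and Yaakobi~\cite{FVY} and by Cullina and Kiyavash~\cite{CK}. The bound of~\cite{CK}, which is the best one known to us, has the form $(1+O(n^{-2}))\,2^n/(n+1)$. All these bounds leave room for $2^{n-O(\log n)}$ more codewords than the conjecture predicts.

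The obstacle is that deletion balls have different sizes. The number $2^n/(n+1)$ is what sphere packing would give if every ball had the average size. In general, such an average value is not an upper bound~\cite{FVY}, because a code may favor words with small balls. The remedy used in~\cite{KK,FVY,CK} is to put weights on the received words so that every ball has weight at least one. The quality of the resulting bound depends on how close the weights of the balls are to one, and the known weights achieve this with polynomial accuracy.

This paper makes two contributions. First, we construct weights that are exponentially accurate and use them to prove that
\begin{equation}\label{eq:intro}
\frac{2^n}{n+1}\;\leq\; N(n)\;\leq\;\frac{2^n}{n+1}+10\left(\frac52\right)^{n/2}.
\end{equation}
The conjecture predicts that the excess of $N(n)$ over $2^n/(n+1)$ grows with exponent $1/3$, in the sense of Corollary~\ref{cor:vt}. No bound below the trivial exponent $1$ was known, and (\ref{eq:intro}) gives $0.661$. The same weights show that all optimal codes are nearly perfect, and they determine the size of the smallest single deletion-covering code to the same precision. Second, we show that for a block of $b$ deletions over any fixed alphabet, the average sphere-packing value is an upper bound up to an exponentially small relative error. For binary codes and $b=2$, this matches a construction of Levenshtein~\cite{Lev67}.

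We do not prove the exact conjecture. Our results also concern a single deletion or a single block, and do not affect the bounds for several separate errors, for which we refer to~\cite{EnGad,YeGe}. The use of weights is taken from~\cite{KK}, and the idea of improving weights step by step appears in~\cite{CK}. The new ingredient is a continuous correction process, together with a factorization of its solution that makes both its sign and its size accessible.

The remainder of the paper has the following structure. Section~\ref{sec:notation} fixes the notation and describes insertions algebraically. Section~\ref{sec:weights} develops sphere packing with approximate weights. Section~\ref{sec:single} proves the main result, and Section~\ref{sec:block} treats blocks of deletions.

\section{Terminology and Notation}\label{sec:notation}

We begin with the codes under study. Let $\Sigma$ be an alphabet of size $q\geq2$, and let $1\leq b\leq n$. For $\bfx\in\Sigma^n$, let $\cB_{D,b}(\bfx)\subseteq\Sigma^{n-b}$ be the set of words obtained by deleting exactly $b$ consecutive symbols of $\bfx$. This set is empty for words shorter than $b$. The length of $\bfx$ is $|\bfx|$, and $\log$ is the logarithm to base two.

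\begin{definition}
A code $\cC\subseteq\Sigma^n$ \textbf{corrects a block of $b$ deletions} if the balls $\cB_{D,b}(\bfx)$, $\bfx\in\cC$, are pairwise disjoint. It is a \textbf{covering code} if their union is $\Sigma^{n-b}$, and it is \textbf{perfect} if both properties hold. The largest size of a code correcting a block of $b$ deletions is $N_q(n,b)$, and $N(n)=N_2(n,1)$.
\end{definition}

Although the balls have different sizes, every received word lies in the same number of them. This fact is well known~\cite{Lev66,SWGY}, and we need the following form of it.

\begin{claim}\label{cl:insert}
Let $\bfz=z_1\cdots z_m$. The words $\bfx$ with $\bfz\in\cB_{D,b}(\bfx)$ are the words
\[
z_1\cdots z_i\,\bfv\,z_{i+1}\cdots z_m,\qquad 0\leq i\leq m,\quad \bfv\in\Sigma^b,\quad v_1\neq z_{i+1}\text{ if }i<m,
\]
and each is listed once. For $m=n-b$, their number is
\[
V_q(n,b)=q^{b}+(n-b)(q-1)q^{b-1}.
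\]
\end{claim}
\begin{IEEEproof}
If $i<m$ and $v_1=z_{i+1}$, then inserting $\bfv$ after position $i$ gives the same word as inserting $v_2\cdots v_bz_{i+1}$ after position $i+1$. Repeating this step brings any insertion to the stated form. In that form, $i$ is the length of the longest common prefix of $\bfx$ and $\bfz$, so $\bfx$ determines $i$ and $\bfv$.
\end{IEEEproof}

In particular, $V_2(n,1)=n+1$. For $0\leq a\leq n$, the VT code is
\[
\cC_{VT}(n,a)=\Big\{\bfx\in\{0,1\}^n:\ \sum_{i=1}^n i\,x_i\equiv a \bmod (n+1)\Big\}.
\]
Each of these $n+1$ codes corrects a single deletion~\cite{Lev66}. Together they partition $\{0,1\}^n$, so each is perfect by Claim~\ref{cl:insert}. With $\phi$ denoting Euler's function, one has~\cite{Sloane}
\begin{equation}\label{eq:vtsize}
|\cC_{VT}(n,0)|=\frac{1}{2(n+1)}\sum_{d\mid n+1,\ d\text{ odd}}\phi(d)\,2^{(n+1)/d}.
\end{equation}

We identify a real function $F$ on finite words with the formal series $\sum_{\bfx}F(\bfx)\,\bfx$. Series are multiplied by concatenating words, so the letters do not commute, and $1$ is the empty word. A series with constant term $1$ is invertible. The part of $F$ supported on words of length $n$ is written $F^{(n)}$. We let $\se$ be the sum of all letters, so that $\se^n$ is the constant function one on $\Sigma^n$.

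The \emph{insertion operator} $U$ sums a function over deletion balls:
\[
(UF)(\bfx)=\sum_{\bfz\in\cB_{D,b}(\bfx)}F(\bfz).
\]
A linear map $T$ on series is a \emph{derivation} if $T(FG)=(TF)G+F(TG)$. In that case $T(F^{-1})=-F^{-1}(TF)F^{-1}$. Let $\delta$ be the derivation, applied word by word, that maps each letter $c$ to $(\se-c)\,\se^{b-1}c$. Claim~\ref{cl:insert} says precisely that
\begin{equation}\label{eq:U}
UF=\delta F+F\,\se^b .
\end{equation}

\begin{example}
Let $q=2$ and $b=1$, and write the letters as $\mathtt0,\mathtt1$. Then $\delta\mathtt0=\mathtt{10}$ and $\delta\mathtt1=\mathtt{01}$. Hence
\[
U(\mathtt{01})=(\delta\mathtt0)\mathtt1+\mathtt0(\delta\mathtt1)+\mathtt{01}\,\se
=\mathtt{101}+\mathtt{001}+\mathtt{010}+\mathtt{011},
\]
which lists the four words whose ball contains $\mathtt{01}$.
\end{example}

Table~\ref{tab:notation} collects the notation used in more than one section.

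\begin{table}[t]
\renewcommand{\arraystretch}{1.3}
\centering
\begin{tabular}{ccc}
Notation & Description & Position in the manuscript\\ \hline
$\cB_{D,b}(\bfx)$ & Words obtained from $\bfx$ by deleting $b$ consecutive symbols. & Section~\ref{sec:notation}\\
$N_q(n,b)$, $N(n)$ & Largest code sizes. & Section~\ref{sec:notation}\\
$V_q(n,b)$ & Number of balls that contain a given received word. & Claim~\ref{cl:insert}\\
$\se$, $U$, $\delta$ & Sum of the letters, insertion operator, and its derivation part. & Equation~(\ref{eq:U})\\ \hline
$w$, $g$ & Weights on the received words, and their residual. & Section~\ref{sec:weights}\\
$G_s$ & Series from which the weights are obtained. & Lemma~\ref{lem:flow}\\
$\nu(E)$ & Size of a perturbation of $1-\se$. & Before Lemma~\ref{lem:positive}
\end{tabular}
\caption{Main notation.}\label{tab:notation}
\end{table}

\section{Sphere Packing with Approximate Weights}\label{sec:weights}

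We first explain how weights bound the size of a code, and then how the weights will be found. Throughout this section $q$ and $b$ are arbitrary, and $V=V_q(n,b)$.

Let $w$ be a real function on $\Sigma^{n-b}$. Its \emph{residual} is the function $g(\bfx)=1-(Uw)(\bfx)$ on $\Sigma^n$, which records how far the weight of each ball is from one. We allow both $w$ and $g$ to take either sign.

\begin{lemma}\label{lem:identity}
Let $\psi$ be the indicator function of a set $\cC\subseteq\Sigma^n$, and let $\mu(\bfz)$ be the number of words of $\cC$ whose ball contains $\bfz$. Then
\begin{equation}\label{eq:identity}
|\cC|-\frac{q^n}{V}=\sum_{\bfz\in\Sigma^{n-b}}w(\bfz)\big(\mu(\bfz)-1\big)+\sum_{\bfx\in\Sigma^n}\Big(\psi(\bfx)-\frac1V\Big)g(\bfx).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Multiply the equality $1=(Uw)(\bfx)+g(\bfx)$ by $\psi(\bfx)-1/V$ and sum over $\bfx$. By Claim~\ref{cl:insert}, each $\bfz$ lies in exactly $V$ balls, so the coefficient of $w(\bfz)$ is $\mu(\bfz)-1$.
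\end{IEEEproof}

For a code that corrects the deletions, $\mu\leq1$. We therefore want weights that are essentially nonnegative and have a very small residual. We obtain them by starting from $w=0$ and continuously adding weight to each received word, in proportion to the current residual of that shorter word. This process couples all lengths, and is described by a linear differential equation.

\begin{lemma}\label{lem:flow}
Let $G_s$ be a series whose coefficients are polynomials in $s$. Suppose that for a constant $\lambda$,
\begin{equation}\label{eq:flow}
G_0=(1-\se)^{-2},\qquad \frac{d}{ds}G_s=-\lambda\,UG_s .
\end{equation}
Then, for any $r\geq0$, the weights $w(\bfz)=\frac{\lambda}{n+1}\int_0^rG_s(\bfz)\,ds$ on $\Sigma^{n-b}$ have residual $g=G_r^{(n)}/(n+1)$.
\end{lemma}
\begin{IEEEproof}
Since $(1-\se)^{-2}=\sum_k(k+1)\se^k$, we have $G_0(\bfx)=n+1$ for $\bfx\in\Sigma^n$. Integrating (\ref{eq:flow}) gives $n+1-G_r(\bfx)=(n+1)(Uw)(\bfx)$.
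\end{IEEEproof}

Written out directly, $G_s(\bfx)$ is an alternating sum over chains of deletions, with exponentially large terms. We will instead write $G_s$ as a product of the inverses of two series close to $1-\se$. The next lemma shows that such inverses are positive. Its proof is an induction on ratios, of the kind familiar from the Lov\'asz local lemma. For a series $E$ with zero constant term, let
\[
\nu(E)=\sum_{k\geq1}2^{k-1}\max_{\bfx\in\Sigma^k}|E(\bfx)|.
\]

\begin{lemma}\label{lem:positive}
If $\nu(E)\leq\eta\leq1/2$, then $H=(1-\se-E)^{-1}$ satisfies $H(\bfx)\geq(1-\eta)^{|\bfx|}$ for every word $\bfx$.
\end{lemma}
\begin{IEEEproof}
Let $h_i=H(x_1\cdots x_i)$, so that $h_0=1$. From $H=1+H(\se+E)$ we get, for $i\geq1$,
\[
h_i=h_{i-1}+\sum_{k=1}^{i}h_{i-k}\,E(x_{i-k+1}\cdots x_i).
\]
Suppose that $h_j\geq(1-\eta)h_{j-1}>0$ for $1\leq j<i$. Since $1-\eta\geq1/2$, we have $0<h_{i-k}\leq2^{k-1}h_{i-1}$ for $1\leq k\leq i$. The sum above is then at most $\nu(E)h_{i-1}$ in absolute value, so $h_i\geq(1-\eta)h_{i-1}$. The result follows by induction.
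\end{IEEEproof}

\section{Single Deletion-Correcting Codes}\label{sec:single}

We now turn to the case $q=2$, $b=1$. The proof has four parts:
\begin{enumerate}
\item We solve (\ref{eq:flow}) in closed form, using the Fourier basis.
\item We show that the solution is positive for $s\leq3/20$.
\item We show that its mean square is exponentially small for $3/20\leq s\leq2/5$.
\item We stop at $s=2/5$ and apply Lemma~\ref{lem:identity}.
\end{enumerate}

\textbf{Part 1. Solving the differential equation.}
Recall that $\se=\mathtt0+\mathtt1$, and let $\sff=\mathtt0-\mathtt1$. A monomial of degree $n$ in $\se$ and $\sff$ is the function $\bfx\mapsto\prod_i(-1)^{x_i}$ on $\{0,1\}^n$, where $i$ ranges over the positions of $\sff$. We have
\[
\delta\se=\mathtt{10}+\mathtt{01}=\tfrac12(\se^2-\sff^2),\qquad
\delta\sff=\mathtt{10}-\mathtt{01}=\tfrac12(\se\sff-\sff\se).
\]
The map $\partial F=2\,\delta F-\se F+F\se$ is again a derivation. By these formulas and (\ref{eq:U}),
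\begin{equation}\label{eq:partial}
\partial\se=\se^2-\sff^2,\qquad \partial\sff=0,\qquad 2\,UF=\partial F+\se F+F\se .
\end{equation}
Thus $\partial$ describes a Riccati equation for $\se$ in which $\sff$ is a constant. The classical linearization of Riccati equations suggests the following definitions. For $k\geq1$, let
\[
p_k=p_k(s)=\frac{s^{k-1}}{(k-1)!}-\frac{s^k}{k!},
\]
which is nonnegative for $0\leq s\leq1$. Set
\begin{equation}\label{eq:AB}
A=1-\sum_{j\geq1}p_{2j}\,\sff^{2j},\qquad B=\sum_{j\geq0}p_{2j+1}\,\sff^{2j},\qquad
M=A-B\se,\qquad \widetilde M=A-\se B .
\end{equation}
Reversing all words turns $M$ into $\widetilde M$, and hence $M^{-1}$ into $\widetilde M^{-1}$.

\begin{lemma}\label{lem:solution}
The series $G_s=M^{-1}\widetilde M^{-1}$ satisfies (\ref{eq:flow}) with $\lambda=2$.
\end{lemma}
\begin{IEEEproof}
Both $M$ and $\widetilde M$ have constant term $1$ and polynomial coefficients, so $G_s$ has polynomial coefficients. At $s=0$ we have $A=B=1$, so $G_0=(1-\se)^{-2}$.

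Since $p_1'=-1$ and $p_k'=p_{k-1}$ for $k\geq2$, we have $dA/ds=-\sff^2B$ and $dB/ds=-A$. Also, $\partial A=\partial B=0$, and $B$ commutes with $\sff$. For the derivation $T=d/ds+\partial$, this gives
\begin{align*}
TM&=-\sff^2B+A\se-B(\se^2-\sff^2)=M\se,\\
T\widetilde M&=-\sff^2B+\se A-(\se^2-\sff^2)B=\se\widetilde M .
\end{align*}
Therefore $T(M^{-1})=-\se M^{-1}$ and $T(\widetilde M^{-1})=-\widetilde M^{-1}\se$, so that $TG_s=-\se G_s-G_s\se$. By (\ref{eq:partial}), this is the equation $dG_s/ds=-2\,UG_s$.
\end{IEEEproof}

\begin{example}\label{ex:small}
The first terms are $G_s^{(0)}=1$, $G_s^{(1)}=2(1-s)\se$, and $G_s^{(2)}=3(1-s)^2\se^2+(2s-s^2)\sff^2$. For $n=3$ and $r=2/5$, Lemma~\ref{lem:flow} gives $w(\mathtt{00})=w(\mathtt{11})\approx0.461$ and $w(\mathtt{01})=w(\mathtt{10})\approx0.323$. The residuals of $\mathtt{000}$, $\mathtt{001}$ and $\mathtt{010}$ are approximately $0.539$, $0.216$ and $-0.107$. In particular, $G_{2/5}$ takes negative values.
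\end{example}

\textbf{Part 2. Positivity for small $s$.}
Negative values do not appear at the start of the process. This gives every received word a definite amount of weight.

\begin{claim}\label{cl:small}
For $0\leq s\leq3/20$ and $\bfz\in\{0,1\}^{n-1}$, we have $G_s(\bfz)\geq n\,(1-10s/3)^{n-1}$.
\end{claim}
\begin{IEEEproof}
Write $M=1-\se-E$. Then $E^{(1)}=-s\se$, and for $k\geq2$, $E^{(k)}$ is $p_k$ times a single monomial in $\se$ and $\sff$. Such a monomial takes the values $\pm1$. Since $\sum_{k\geq1}2^{k-1}p_k=(\exp(2s)+1)/2$,
\[
\nu(E)=s+\sum_{k\geq2}2^{k-1}p_k=2s+\frac{\exp(2s)-1}{2}\leq\frac{10s}{3}\leq\frac12 .
\]
The first inequality holds at $s=0$ and $s=3/20$, and hence between them by convexity. The same bound holds for $\widetilde M$. Lemma~\ref{lem:positive} therefore applies to both factors of $G_s$ with $\eta=10s/3$. It remains to sum over the $n$ ways of cutting $\bfz$ into a prefix and a suffix.
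\end{IEEEproof}

\textbf{Part 3. Bounding the mean square.}
For a function $F$ on $\{0,1\}^n$, let $\|F\|^2=2^{-n}\sum_{\bfx}F(\bfx)^2$. The monomials of degree $n$ in $\se$ and $\sff$ are orthonormal for this norm. Moreover, $\|F_1F_2\|=\|F_1\|\,\|F_2\|$ whenever each factor is supported on a single length. Define $\alpha_j$ and $\beta_j$, which depend on $s$, by
\[
A^{-1}=\sum_{j\geq0}\alpha_j\,\sff^{2j},\qquad A^{-1}B=\sum_{j\geq0}\beta_j\,\sff^{2j}.
\]

\begin{lemma}\label{lem:norm}
Suppose that $y>0$ and $K$ satisfy
\begin{equation}\label{eq:conditions}
\sum_{j\geq0}\beta_j^2\,y^{2j+1}\leq1,\qquad \sum_{j\geq0}\alpha_j^2\,y^{2j}\leq K .
\end{equation}
Then $\|G_s^{(n)}\|\leq(n+1)\,K\,y^{-n/2}$ for all $n\geq0$.
\end{lemma}
\begin{IEEEproof}
Let $H=M^{-1}$. Since $M=A(1-A^{-1}B\se)$,
\[
H=\sum_{k\geq0}(A^{-1}B\se)^kA^{-1}
=\sum_{k\geq0}\ \sum_{j_0,\ldots,j_k\geq0}\beta_{j_1}\cdots\beta_{j_k}\alpha_{j_0}\;\sff^{2j_1}\se\cdots\sff^{2j_k}\se\,\sff^{2j_0}.
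\]
The monomials in this sum are distinct, so $\|H^{(n)}\|^2$ is the sum of the squared coefficients of those of degree $n$.

Let $u_m$ be the sum of $\prod_{i=1}^k\beta_{j_i}^2y^{2j_i+1}$ over all $k\geq0$ and all $(j_1,\ldots,j_k)$ with $\sum_i(2j_i+1)=m$. Then $u_0=1$, and for $m\geq1$,
\[
u_m=\sum_{2j+1\leq m}\beta_j^2\,y^{2j+1}\,u_{m-2j-1}.
\]
By (\ref{eq:conditions}) and induction, $u_m\leq1$ for all $m$. Hence
\[
y^n\|H^{(n)}\|^2=\sum_{2j\leq n}u_{n-2j}\,\alpha_j^2\,y^{2j}\leq K .
\]
Reversal preserves the norm, so $\widetilde H=\widetilde M^{-1}$ obeys the same bound. Finally, $G_s^{(n)}=\sum_{i=0}^nH^{(i)}\widetilde H^{(n-i)}$, and each of these $n+1$ terms has norm at most $Ky^{-n/2}$.
\end{IEEEproof}

The next claim supplies the constants. It is proved in Appendix~\ref{app:constants}.

\begin{claim}\label{cl:constants}
The conditions (\ref{eq:conditions}) hold in the following cases:
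\begin{enumerate}
\item $s=2/5$, $y=8/5$ and $K=3/2$;
\item $3/20\leq s\leq2/5$, $y=32/25$ and $K=1.26$.
\end{enumerate}
\end{claim}

\textbf{Part 4. Combining the estimates.}
The weight added after $s=3/20$ may be negative. To make the total negative, however, it must first cancel the weight provided by Part~2. For this reason only its square enters the final bound.

\begin{lemma}\label{lem:weights}
For every $n\geq3$, there are functions $w$ and $d\geq0$ on $\{0,1\}^{n-1}$ such that
\begin{equation}\label{eq:wlower}
w(\bfz)\geq\frac{1}{4(n+1)}-d(\bfz)\quad\text{for all }\bfz,\qquad
\sum_{\bfz}d(\bfz)\leq0.256\,(n+1)\Big(\frac{25}{16}\Big)^{n},
\end{equation}
and such that the residual of $w$ satisfies $\sum_{\bfx}|g(\bfx)|\leq\frac32\,(5/2)^{n/2}$.
\end{lemma}
\begin{IEEEproof}
Let $w=w_0+w_1$, where
\[
w_0(\bfz)=\frac{2}{n+1}\int_0^{3/20}G_s(\bfz)\,ds,\qquad
w_1(\bfz)=\frac{2}{n+1}\int_{3/20}^{2/5}G_s(\bfz)\,ds .
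\]
By Lemmas~\ref{lem:flow} and~\ref{lem:solution}, $g=G_{2/5}^{(n)}/(n+1)$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:norm}, and the first case of Claim~\ref{cl:constants} give
\[
\sum_{\bfx}|g(\bfx)|\leq2^n\|g\|\leq\frac32\,2^n\Big(\frac58\Big)^{n/2}=\frac32\Big(\frac52\Big)^{n/2}.
\]

By Claim~\ref{cl:small}, and since $n\geq3$,
\[
w_0(\bfz)\geq\frac{2n}{n+1}\int_0^{3/20}\Big(1-\frac{10s}{3}\Big)^{n-1}ds=\frac{3\,(1-2^{-n})}{5(n+1)}\geq\frac{1}{2(n+1)} .
\]
Let $d(\bfz)=(n+1)\,w_1(\bfz)^2$. The arithmetic--geometric mean inequality gives $|w_1(\bfz)|\leq\frac{1}{4(n+1)}+d(\bfz)$, and the first inequality in (\ref{eq:wlower}) follows.

By Lemma~\ref{lem:norm} and the second case of Claim~\ref{cl:constants},
\[
\|w_1\|\leq\frac{2}{n+1}\cdot\frac14\cdot1.26\,n\Big(\frac{25}{32}\Big)^{(n-1)/2}\leq0.63\Big(\frac{25}{32}\Big)^{(n-1)/2}.
\]
Thus $\sum_{\bfz}w_1(\bfz)^2=2^{n-1}\|w_1\|^2\leq0.4\,(25/16)^{n-1}=0.256\,(25/16)^n$, which is the second inequality.
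\end{IEEEproof}

We can now prove the main result.

\begin{theorem}\label{th:main}
Let $n\geq3$, and let $\cC\subseteq\{0,1\}^n$ be a single deletion-correcting code. Let $\cZ$ be the set of words of length $n-1$ that lie in the ball of no codeword. Then
\[
|\cC|+\frac{|\cZ|}{4(n+1)}\;\leq\;\frac{2^n}{n+1}+10\Big(\frac52\Big)^{n/2}.
\]
\end{theorem}
\begin{IEEEproof}
Apply Lemma~\ref{lem:identity} with the weights of Lemma~\ref{lem:weights}. Here $\mu-1$ equals $-1$ on $\cZ$ and $0$ elsewhere, and $|\psi-1/(n+1)|\leq1$. Therefore
\[
|\cC|-\frac{2^n}{n+1}\leq-\frac{|\cZ|}{4(n+1)}+0.256\,(n+1)\Big(\frac{25}{16}\Big)^{n}+\frac32\Big(\frac52\Big)^{n/2}.
\]
With $\epsilon=0.0118$ we have $25/16\leq\exp(-\epsilon)\sqrt{5/2}$. Also, $(n+1)\exp(-\epsilon n)\leq\exp(\epsilon-1)/\epsilon<32$ for all $n\geq0$. The last two terms thus sum to at most $(0.256\cdot32+1.5)(5/2)^{n/2}<10\,(5/2)^{n/2}$.
\end{IEEEproof}

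The following corollary states what the theorem gives for the optimality conjecture.

\begin{corollary}\label{cor:vt}
For $n\geq3$,
\[
0\leq N(n)-|\cC_{VT}(n,0)|\leq10\,(5/2)^{n/2}.
\]
The balls of a code of size $N(n)$ cover all but at most $40(n+1)(5/2)^{n/2}$ of the $2^{n-1}$ received words. Furthermore,
\[
\frac13\;\leq\;\limsup_{n\to\infty}\frac1n\log\Big(1+N(n)-\frac{2^n}{n+1}\Big)\;\leq\;\frac12\log\frac52\;<\;0.661 .
\]
\end{corollary}
\begin{IEEEproof}
By (\ref{eq:vtsize}), $N(n)\geq|\cC_{VT}(n,0)|\geq2^n/(n+1)$. All the upper bounds now follow from Theorem~\ref{th:main}. When $3$ divides $n+1$, the term $d=3$ of (\ref{eq:vtsize}) contributes $2^{(n+1)/3}/(n+1)$, which gives the lower bound $1/3$.
\end{IEEEproof}

Since (\ref{eq:identity}) is an equality, the same weights also bound covering codes from below. Earlier lower bounds for these codes are within a factor $1-O(1/n)$ of the size of a VT code~\cite{KKS,LRSY}.

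\begin{corollary}\label{cor:cover}
The smallest binary single deletion-covering code of length $n$ has $2^n/(n+1)-O((5/2)^{n/2})$ codewords. Every perfect binary single deletion-correcting code has $2^n/(n+1)\pm O((5/2)^{n/2})$ codewords.
\end{corollary}
\begin{IEEEproof}
For a covering code, $0\leq\mu-1\leq n$. Since $w\geq-d$, the right side of (\ref{eq:identity}) is at least $-n\sum_{\bfz}d(\bfz)-\sum_{\bfx}|g(\bfx)|$. This is $-O((5/2)^{n/2})$ because $25/16<\sqrt{5/2}$. On the other hand, the smallest VT code is a covering code with at most $2^n/(n+1)$ codewords. The second statement follows from the first and Theorem~\ref{th:main}.
\end{IEEEproof}

\begin{remark}
The proof of Theorem~\ref{th:main} also applies to a fractional code, that is, to a function $\psi$ with values in $[0,1]$ that covers each received word with total mass $\mu\leq1$. The constant function $1/(n+1)$ is such a code. Hence the optimal value of the linear program of~\cite{KK}, called the generalized sphere packing bound in~\cite{FVY}, also lies between the two bounds in (\ref{eq:intro}).
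\end{remark}

\section{Codes for Correcting a Block of Deletions}\label{sec:block}

We next consider a block of $b$ deletions over an alphabet of size $q$, where $b$ and $q$ are fixed. For binary codes, Schoeny, Wachter-Zeh, Gabrys and Yaakobi~\cite{SWGY} extended the method of~\cite{KK} to obtain $N_2(n,b)\leq(2^{n-b+1}-2^b)/(n-2b+1)$. This exceeds the average sphere-packing value $2^n/V_2(n,b)=2^{n-b+1}/(n-b+2)$ by a factor $1+\Theta(1/n)$.

In this generality we do not have a closed form such as (\ref{eq:AB}). The solution of (\ref{eq:flow}) still factors, however, and so it is positive for small $s$. We stop the process while it is positive. The size of the residual is then simply its sum, which can be computed exactly. Let
\[
s_b=\frac{1}{(b+1)\,2^{b+2}} .
\]

\begin{lemma}\label{lem:blockpositive}
Equation (\ref{eq:flow}) with $\lambda=1$ has a solution $G_s$, with coefficients polynomial in $s$, such that $G_s(\bfx)>0$ for every word $\bfx$ and all $0\leq s\leq s_b$.
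\end{lemma}
\begin{IEEEproof}
Define linear operators by $\Lambda_0F=\delta F$ and $\Lambda_1F=\delta F-\se^bF$, and let
\[
M_i=\sum_{j\geq0}\frac{(-s)^j}{j!}\,\Lambda_i^j(1-\se),\qquad i=0,1.
\]
Each $\Lambda_i$ increases length by $b$. Hence $M_i$ has constant term $1$ and polynomial coefficients, and $dM_i/ds=-\Lambda_iM_i$. For the derivation $T=d/ds+\delta$, this reads $TM_0=0$ and $TM_1=\se^bM_1$. The series $G_s=M_0^{-1}M_1^{-1}$ therefore satisfies $TG_s=-G_s\se^b$. By (\ref{eq:U}), $dG_s/ds=-UG_s$. Clearly $G_0=(1-\se)^{-2}$.

Suppose that $F$ is supported on length $k$ and that $|F|\leq1$. A value of $\delta F$ is a sum of at most $k$ values of $F$, one for each position of the inserted block. Thus $|\Lambda_iF|\leq k+1$. It follows that $\Lambda_i^j1$ and $\Lambda_i^j\se$, which are supported on the lengths $jb$ and $jb+1$, are bounded in absolute value by
\[
\prod_{\ell=0}^{j-1}(\ell b+2)\leq(b+1)^j\,j! .
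\]
Write $M_i=1-\se-E_i$. Since $\nu$ is subadditive, for $0\leq s\leq s_b$ we get
\[
\nu(E_i)\leq\sum_{j\geq1}s^j(b+1)^j\big(2^{jb-1}+2^{jb}\big)\leq\frac32\sum_{j\geq1}4^{-j}=\frac12 .
\]
By Lemma~\ref{lem:positive}, both factors of $G_s$ have positive coefficients.
\end{IEEEproof}

Let $\gamma_n(s)=q^{-n}\sum_{\bfx\in\Sigma^n}G_s(\bfx)$ be the mean of this solution on words of length $n$.

\begin{claim}\label{cl:mean}
We have $\gamma_n(s_b)=O(\exp(-s_bn/2))$.
\end{claim}
\begin{IEEEproof}
Let $\kappa=(q-1)/q$, so that $V_q(n,b)=q^b(1+\kappa(n-b))$. Summing (\ref{eq:flow}) over $\Sigma^n$ and using Claim~\ref{cl:insert} gives
\[
\gamma_n(0)=n+1,\qquad \gamma_n'=-\big(1+\kappa(n-b)\big)\gamma_{n-b},
\]
where $\gamma_m=0$ for $m<0$. These equations determine all the $\gamma_n$. In terms of $\Gamma=\sum_n\gamma_n(s)y^n$ and the operator $L=\frac{\partial}{\partial s}+\kappa y^{b+1}\frac{\partial}{\partial y}$, they say that $L\Gamma=-y^b\,\Gamma$, with $\Gamma=(1-y)^{-2}$ at $s=0$.

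Let $R=1+\kappa bsy^b$. Then $LR=\kappa by^bR$, and hence $L(yR^{-1/b})=0$ and $L(R^{-1/(\kappa b)})=-y^bR^{-1/(\kappa b)}$. Therefore
\[
\Gamma=R^{-1/(\kappa b)}\,\big(1-yR^{-1/b}\big)^{-2}.
\]
Fix $s=s_b$. The right side is analytic in $y$ at every point of the real interval $[0,y_*)$, where $y_*=(1-\kappa bs_b)^{-1/b}$. Its Taylor coefficients are positive by Lemma~\ref{lem:blockpositive}. Pringsheim's theorem~\cite[Theorem~IV.6]{FS} states that a power series with nonnegative coefficients and finite radius of convergence $\rho>0$ is singular at $y=\rho$. The radius of convergence of $\Gamma$ is thus at least $y_*$. Since $y_*>\exp(\kappa s_b)\geq\exp(s_b/2)$, the claim follows.
\end{IEEEproof}

\begin{theorem}\label{th:block}
For fixed $q\geq2$ and $b\geq1$,
\[
N_q(n,b)\leq\frac{q^{\,n-b+1}}{(q-1)(n-b+1)+1}\,\Big(1+O\big(\exp(-s_bn/2)\big)\Big).
\]
\end{theorem}
\begin{IEEEproof}
The fraction equals $q^n/V$, where $V=V_q(n,b)$. Use the weights of Lemma~\ref{lem:flow} with $r=s_b$. By Lemma~\ref{lem:blockpositive}, both $w$ and $g$ are positive. For a code that corrects a block of $b$ deletions, the first sum in (\ref{eq:identity}) is therefore at most zero. The second is at most $\sum_{\bfx}g(\bfx)=q^n\gamma_n(s_b)/(n+1)$. Since $V\leq q^b(n+1)$, the result follows from Claim~\ref{cl:mean}.
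\end{IEEEproof}

Levenshtein~\cite{Lev67} constructed binary codes of length $n$ with at least $2^{n-1}/n$ codewords that correct one deletion or two adjacent deletions. Since $V_2(n,2)=2n$, we obtain the following corollary.

\begin{corollary}\label{cor:two}
The largest binary code of length $n$ that corrects a block of at most two deletions has
\[
\frac{2^{n-1}}{n}\,\Big(1+O\big(\exp(-n/96)\big)\Big)
\]
codewords. The same holds for a block of exactly two deletions.
\end{corollary}

\begin{remark}
The bounds apply to every code that corrects these deletions together with other errors, and so to the codes in the Damerau distance of~\cite{GYM}. A binary code for one deletion or one adjacent transposition has redundancy at least $\log(n+1)-O(n\,(5/8)^{n/2})$. A binary code for a block of at most $b$ deletions has redundancy at least $\log(n-b+2)+b-1-O(\exp(-s_bn/2))$. These bounds make no use of transpositions.
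\end{remark}

\section{Conclusion}

We showed that the sphere-packing bound computed with the average ball size holds for a deletion, and for a block of deletions, up to an exponentially small relative error. The proof rests on the fact that insertion acts as a derivation on words, apart from a boundary term. As a consequence, the VT codes and Levenshtein's codes for two adjacent deletions can be improved by at most an exponentially small fraction. Table~\ref{tab:summary} lists the results.

\begin{table}[t]
\renewcommand{\arraystretch}{1.4}
\centering
\begin{tabular}{c|c|c}
Code description & Position in the manuscript & Optimal size\\ \hline
Binary, correcting one deletion & Theorem~\ref{th:main} & $2^n/(n+1)+O(2^{0.661n})$\\
Binary, covering for one deletion & Corollary~\ref{cor:cover} & $2^n/(n+1)-O(2^{0.661n})$\\
Binary, correcting a block of at most two deletions & Corollary~\ref{cor:two} & $(1+O(\exp(-n/96)))\,2^{n-1}/n$\\
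$q$-ary, correcting a block of $b$ deletions & Theorem~\ref{th:block} & at most $(1+2^{-\Omega(n)})\,q^n/V_q(n,b)$
\end{tabular}
\caption{Summary of results.}\label{tab:summary}
\end{table}

The exact optimality of $\cC_{VT}(n,0)$ remains open. By Corollary~\ref{cor:vt}, a counterexample of large length would have to be nearly perfect, so a natural next step is to describe the nearly perfect codes. Other open problems are to lower the exponent $0.661$ toward $1/3$, and to decide whether Theorem~\ref{th:block} is asymptotically tight when $q\geq3$ or $b\geq3$.

\appendices

\section{Proof of Claim~\ref{cl:constants}}\label{app:constants}

Let $0\leq s\leq2/5$ and $\theta=7/20$. By (\ref{eq:AB}), we have $\alpha_0=1$ and $\beta_0=1-s$, and for $j\geq1$,
\begin{equation}\label{eq:rec}
\alpha_j=\sum_{i=1}^jp_{2i}\,\alpha_{j-i},\qquad \beta_j=p_{2j+1}+\sum_{i=1}^jp_{2i}\,\beta_{j-i}.
\end{equation}
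In particular, all these numbers are nonnegative.

\emph{The condition on $\alpha_j$.} At $s=2/5$ we have $p_2=0.32$ and $p_4=0.0096$. For $i\geq3$ we use $p_{2i}\theta^{-i}\leq s^{2i-1}\theta^{-i}/(2i-1)!$. This upper bound is less than $0.002$ for $i=3$, and it decreases by a factor of at least two when $i$ increases by one. Hence
\begin{equation}\label{eq:theta}
\sum_{i\geq1}p_{2i}\,\theta^{-i}\leq0.915+0.079+0.004<1 .
\end{equation}
For $k\geq2$ we have $p_k'=p_{k-1}\geq0$, so (\ref{eq:theta}) holds for all $s\leq2/5$. By (\ref{eq:rec}) and induction, $\alpha_j\leq\theta^j$. Thus $\sum_j\alpha_j^2y^{2j}\leq1/(1-\theta^2y^2)$. For $y=8/5$ this is $1/0.6864<3/2$. For $y=32/25$ it is less than $1/0.799<1.26$.

\emph{The condition on $\beta_j$ in the first case.} Let $s=2/5$. We show that $\beta_j\leq\frac34\theta^j$ for $j\geq1$. First,
\[
\beta_1=p_3+p_2\beta_0<0.0694+0.192<0.2625=\tfrac34\theta .
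\]
For $j\geq2$, we have $p_{2j+1}\leq s^{2j}/(2j)!=p_{2j}\,s/(2j-s)\leq p_{2j}/9$. Hence $p_{2j+1}+p_{2j}\beta_0\leq(\frac19+\frac35)p_{2j}\leq\frac34p_{2j}$. By (\ref{eq:rec}), (\ref{eq:theta}) and induction,
\[
\beta_j\leq\frac34\sum_{i=1}^jp_{2i}\,\theta^{j-i}\leq\frac34\,\theta^j .
\]
For $y=8/5$ we have $\theta^2y^2=0.3136$, and so
\[
\sum_{j\geq0}\beta_j^2\,y^{2j+1}\leq\frac85\left(\frac{9}{25}+\frac{9}{16}\cdot\frac{0.3136}{0.6864}\right)<0.99 .
\]

\emph{The condition on $\beta_j$ in the second case.} Let $y=32/25$. Since $\theta y<1$, we may substitute the number $y$ for $\sff^2$ in $A$, $B$ and $A^{-1}$, and all three series converge absolutely. The series $A$ and $B$ become
\[
\cosh(s\sqrt y)-\sqrt y\,\sinh(s\sqrt y)\qquad\text{and}\qquad\cosh(s\sqrt y)-\sinh(s\sqrt y)/\sqrt y,
\]
respectively. Let $\tau=\tanh(s\sqrt y)/\sqrt y$, so that $\tau\leq s<1/y$. Then
\[
\sum_{j\geq0}\beta_j\,y^j=\frac{1-\tau}{1-y\tau}\leq\frac{1-s}{1-ys},
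\]
because the middle expression increases with $\tau$ when $y>1$. Subtracting $\beta_0=1-s$ gives $\sum_{j\geq1}\beta_jy^j\leq ys(1-s)/(1-ys)$. A sum of squares of nonnegative numbers is at most the square of their sum, so
\begin{equation}\label{eq:convex}
\sum_{j\geq0}\beta_j^2\,y^{2j+1}\leq y(1-s)^2+y^3\left(\frac{s(1-s)}{1-ys}\right)^2 .
\end{equation}
The function $s(1-s)/(1-ys)=s+(y-1)s^2/(1-ys)$ is a power series in $s$ with nonnegative coefficients. The right side of (\ref{eq:convex}) is therefore convex on $[3/20,2/5]$. It is less than $0.978$ at $s=3/20$ and less than $0.969$ at $s=2/5$, so it is less than one on the whole interval. This completes the proof.

\end{document}
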